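\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{On Self-Similar Singularity Formation of the Hou--Lei Model\\ with Fractional Dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Hou--Lei model is the 3D axisymmetric Navier--Stokes system with its convection term removed. We prove that it blows up in the whole space, from smooth compactly supported data and without force, when both the swirl and the vorticity are damped by $\nu(-\Delta)^\gamma$ with any $0\le\gamma<1/2$. The singularity is asymptotically self-similar, has the rate $(T-t)^{-1}$, and concentrates on a circle. The range of $\gamma$ is optimal for singularities away from the symmetry axis. The main step is to construct smooth self-similar profiles of the planar inviscid system whose exponents are arbitrarily close to the energy-critical one. Each profile consists of two colliding Liouville bubbles. No computer assistance is used. The case $\gamma=1$ remains open.
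\end{abstract}

\textbf{Key words}: Self-similar blowup, Hou--Lei model, fractional dissipation, Liouville equation.

\section{Introduction}

To isolate the role of convection in incompressible flow, Hou and Lei \cite{HL} deleted it from the axisymmetric Navier--Stokes equations, written for $u=u^\theta/r$ and $\psi=\psi^\theta/r$. With $v=\psi_z$ and a general order of dissipation, their model is
\begin{equation}\label{model}
u_t+\nu\Lambda^{2\gamma}u=2uv,\qquad v_t+\nu\Lambda^{2\gamma}v=-Pu^2,\qquad P=\partial_z^2\Delta^{-1}.
\end{equation}
Here $\Delta=\partial_r^2+\frac3r\partial_r+\partial_z^2$ is the Laplacian of $\R^5$ acting on axisymmetric functions, that is, functions of $(r,z)$, and $\Lambda=(-\Delta)^{1/2}$. The original model has $\gamma=1$. It keeps the energy identity of the Navier--Stokes equations, and the computations in \cite{HL} suggest an asymptotically self-similar blowup at the rate $(T-t)^{-1}$. To understand this, Hou, Li, Shi, Wang and Yu \cite{HLSWY} replaced $-P$ by the Hilbert transform on the line. They proved blowup for the resulting inviscid system. Self-similarity, and the survival of the singularity under dissipation, were supported there by numerics only.

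In this paper we establish both phenomena for the 3D model itself.

\begin{theorem}\label{main}
Let $0\le\gamma<1/2$ and $\nu\ge0$. There are $\alpha>2\gamma$, $T,\lambda>0$, a profile $(U,V)$ as in Theorem \ref{profile}, and axisymmetric $u_0,\psi_0\in C_c^\infty(\R^5)$ with the following property. The solution of \eqref{model} with data $(u_0,\partial_z\psi_0)$ is smooth and has finite energy on $[0,T)$, and
\begin{equation}\label{asym}
\sup_{r,z}\Big|\,\alpha(T-t)\,(u,v)(r,z,t)-(U,V)\Big(\frac{r-1}{\ell},\frac z\ell\Big)\Big|\le C\ell^\lambda,\qquad \ell=\big(\alpha(T-t)\big)^{1/\alpha}.
\end{equation}
In particular, $\|u(t)\|_{L^\infty}$ is comparable to $(T-t)^{-1}$ as $t\to T$.
\end{theorem}

By \eqref{asym} and \eqref{decay} below, this solution satisfies
\begin{equation}\label{axis}
\int_0^T\|(u,v)(t)\|_{L^\infty(\{r\le r_0\})}\,dt<\infty
\end{equation}
for every $r_0<1$. The next theorem shows that $\gamma=1/2$ is the exact threshold for such singularities.

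\begin{theorem}\label{sharp}
Let $1/2\le\gamma\le1$ and $\nu>0$. If a smooth axisymmetric solution of \eqref{model} on $[0,T)$, $T<\infty$, satisfies \eqref{axis} for some $r_0>0$, then it extends smoothly beyond $T$.
\end{theorem}

Near a circle the model reduces to the inviscid system in the plane, where $P$ is formed with the planar Laplacian. Most of the work goes into finding self-similar solutions of that system. We write $D=x\cdot\nabla$ and $\br x=(1+|x|^2)^{1/2}$.

\begin{theorem}\label{profile}
There are exponents $\alpha$ arbitrarily close to $1$ for which the system
\begin{equation}\label{prof}
(D+\alpha)U=2UV,\qquad (D+\alpha)V=-PU^2\qquad\text{in }\R^2
\end{equation}
has a smooth solution with $U\not\equiv0$ and
\begin{equation}\label{decay}
|\nabla^jU|+|\nabla^jV|\le C_j\br x^{-3/4}\qquad(j\ge0).
\end{equation}
\end{theorem}

A posteriori, \eqref{asym} and the energy identity force $\alpha\le1$.

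The idea is as follows. The planar system has traveling waves in the $z$ direction for which $u^2$ is a bubble of the Liouville equation. Two thin bubbles that approach each other at constant speed almost form a profile with $\alpha=1$, provided that $U$ vanishes to third order at the point of collision. The cubic Taylor polynomial of $U$ at that point is free, and we use its coefficients, together with $\alpha$, to meet the solvability conditions. The key tool is Proposition \ref{key}. It shows that, after two integrations along rays, $P$ becomes the sum of a logarithmic potential and a Volterra operator. The construction can therefore be carried out in weighted $L^\infty$ spaces.

The closest earlier results are due to Hou, Shi and Wang \cite{HSW} and to Hou, Lei, Luo, Wang and Zou \cite{HL12,HLLWZ}. They prove blowup in domains with boundary by testing $\log u$ against a positive function. These results have no dissipation in the swirl equation, and they give neither a rate nor a profile. Self-similar singularities of the inviscid model were computed by Hou, Jin and Liu \cite{HJL}. Global regularity under strong fractional dissipation was studied by Tao and Wu \cite{TW}, and self-similar blowup for one-dimensional reductions is proved in \cite{HW,HQW}. For the fluid equations themselves, blowup has recently been obtained for Euler without force (see e.g.\ \cite{Zheng}) and for Navier--Stokes with a force \cite{CMZ,OAI,LR}. Those constructions rely on convection. To our knowledge, neither a smooth self-similar singularity nor an unforced singularity with dissipation in the swirl equation has appeared in the literature for \eqref{model}.

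We borrow three general ideas. The finite-dimensional reduction around a Liouville bubble is classical \cite{BP,DKM}. Dissipation is treated as a decaying perturbation of a possibly unstable inviscid profile, as in Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} and Oh and Pasqualotto \cite{OP}. The passage from the plane to three dimensions uses an inner--outer splitting in the spirit of \cite{DDW}.

We do not reach the full Laplacian. By Theorem \ref{sharp}, a singularity with $\gamma\ge1/2$ must involve the axis, as does the one computed in \cite{HL}. Our mechanism does not produce such a singularity, and the case $\gamma=1$ of the Hou--Lei problem remains open. We also make no claim of stability.

Section 2 derives the integral form of the profile equation, and Section 3 records the local theory. Theorems \ref{profile}, \ref{main} and \ref{sharp} are proved in Sections 4, 5 and 6, respectively.

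\section{Properties of the planar system}

Let $x=(s,z)\in\R^2$, $\zeta=z+is=|x|e^{i\theta}$, and $\alpha=1-\varepsilon$ with $|\varepsilon|<1/10$. In the plane,
\begin{equation}\label{P}
-PW(x)=\frac1{2\pi}\re\,\mathrm{p.v.}\!\int\frac{W(x')}{(\zeta-\zeta')^2}\,dx'-\frac12W(x).
\end{equation}
Given a homogeneous cubic polynomial $p$, we look for a constant $A>0$ and an even function $G$, and put
\begin{equation}\label{ansatz}
U=\sqrt A\,p\,e^{G/2},\qquad V=\tfrac14(2\alpha+6+DG),\qquad W=4U^2 .
\end{equation}
The first equation of \eqref{prof} then holds identically. The second follows from
\begin{align}
D(D+\alpha)G&=PW(0)-PW,\label{Geq}\\
-PW(0)&=\alpha(2\alpha+6).\label{origin}
\end{align}
Even functions of $x$ are functions of $w=\zeta^2=|w|e^{i\varphi}$, where $\varphi=2\theta\in(-\pi,\pi]$. We write $dw$ for area measure and set $\mu=W/(4|w|^2)$ and $p_\theta=p(\sin\theta,\cos\theta)$. The relation $W=4Ap^2e^G$ becomes $\mu=A|w|p_\theta^2e^G$.

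For $t\in\mathbb C\setminus[1,\infty)$ define
\[
H(t)=-\log(1-t)+\varepsilon H_1(t),\qquad H_1(t)=-\frac12\int_0^1\sigma^{\alpha/2-1}\log(1-\sigma t)\,d\sigma .
\]
Then $2tH_1'+\alpha H_1=-\log(1-t)$. From this identity and the definition we get
\begin{gather}
|H_1(t)|\le C\log(2+|t|),\qquad |\im H(t)|\le C,\qquad |H'(t)|\le\frac{C\log(2+|t|)}{|1-t|},\label{H}\\
H_1(t)=H_1(1)-\tfrac12(t-1)\log|t-1|+O(|t-1|)\qquad(t\to1).\label{H1}
\end{gather}
Only $\im H$ jumps across the cut. We define $G[\mu]=K\mu-J\mu$, where
\begin{align*}
K\mu(w)&=\frac1{2\pi}\int\re\big(e^{-i\varphi'}H(w/w')\big)\,\mu(w')\,dw',\\
J\mu(w)&=\frac2\alpha\sin^2\theta\int_0^{|w|}\Big(1-\big(\rho/|w|\big)^{\alpha/2}\Big)\mu(\rho e^{i\varphi})\,\rho\,d\rho .
\end{align*}
In the variable $x$,
\begin{equation}\label{J}
J\mu=\sin^2\theta\int_0^1k(\sigma)W(\sigma x)\,d\sigma,\qquad k(\sigma)=\frac{1-\sigma^\alpha}{\alpha\sigma}.
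\end{equation}
The operator $F\mapsto\int_0^1k(\sigma)F(\sigma x)\,d\sigma$ inverts $D(D+\alpha)$ on functions that vanish like a power of $|x|$ at the origin.

As $w$ runs over a segment $[w_1,w_2]$ that avoids $0$, the ratio $w/w'$ meets the cut only if $w'$ lies in the triangle $\Sigma$ with vertices $0,w_1,w_2$. Hence \eqref{H} gives
\begin{equation}\label{lip}
|K\mu(w_1)-K\mu(w_2)|\le C|w_1-w_2|\sup_{w\in[w_1,w_2]}\int\frac{\log(2+|w/w'|)}{|w-w'|}|\mu|\,dw'+C\int_\Sigma|\sin\varphi'|\,|\mu|\,dw'.
\end{equation}

\begin{proposition}\label{key}
Let $\mu$ be a Borel function with $|\mu|\le C|w|\br w^{-15/4}$, and let $W=4|w|^2\mu$. Then the value of \eqref{P} at the origin is
\begin{equation}\label{PW0}
-PW(0)=\frac1\pi\int\cos\varphi\;\mu\,dw,
\end{equation}
and $G[\mu]$ solves \eqref{Geq} in distributions on $\R^2\setminus\{0\}$. Moreover, $K\mu$ is a Lipschitz function of $x$ that vanishes at $0$.
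\end{proposition}

\begin{proof}
On a half plane in $x'$ we have $e^{-i\varphi'}\mu\,dw'=W\,dx'/w'$. This gives \eqref{PW0}. On functions of $t=w/w'$ the operator $D$ acts as $2(t\partial_t+\bar t\partial_{\bar t})$, which is tangent to the cut. Therefore, in distributions,
\[
(D+\alpha)H=\frac{2t}{1-t}-\log(1-t),\qquad D(D+\alpha)H=\mathrm{p.v.}\,\frac{2(1+t)}{(1-t)^2}-2-4\pi\delta_{t=1}.
\]
Since $(\zeta-\zeta')^{-2}+(\zeta+\zeta')^{-2}=2(1+t)/(w'(1-t)^2)$, formula \eqref{P} yields
\[
D(D+\alpha)K\mu=\big(-PW+\tfrac12W\big)+PW(0)-\tfrac12\cos2\theta\,W=PW(0)-PW+\sin^2\theta\,W.
\]
By \eqref{J}, the last term equals $D(D+\alpha)J\mu$. Finally, $H(0)=0$, and \eqref{lip} gives $|\nabla_wK\mu|\le C\br w^{-1/2}$. Thus $|\nabla_xK\mu|\le C$.
\end{proof}

\section{Local well-posedness}

For pairs $f=(f_1,f_2)$ and $g=(g_1,g_2)$ on $\R^d$, let
\[
Q_d(f,g)=\big(f_1g_2+f_2g_1,\,-P(f_1g_1)\big).
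\]
Then \eqref{model} reads $f_t+\nu\Lambda^{2\gamma}f=Q_5(f,f)$. Let $0\le\gamma\le1$, $1<q<\infty$ and $m>5/q$. The semigroup $e^{-t\Lambda^{2\gamma}}$ is contractive on $L^q$, the operator $P$ is bounded on $L^q$, and
\[
\|Q_5(f,f)\|_{W^{m,q}}\le C\|f\|_{L^\infty}\|f\|_{W^{m,q}}.
\]
Picard iteration and Gronwall's inequality give a unique maximal solution in $C([0,T);W^{m,q})$. It can be continued as long as $\int\|f\|_{L^\infty}dt$ is finite. In particular, the lifespan of a solution with $C_c^\infty$ data does not depend on $m$ or $q$.

If $v_0=\partial_z\psi_0$, we define $\psi$ by $\psi_t+\nu\Lambda^{2\gamma}\psi=(-\Delta)^{-1}\partial_zu^2$, so that $v=\psi_z$. We call the solution smooth if $u$ and $\nabla\psi$ are continuous in time with values in every $H^m$. This is the case when $u_0,\psi_0\in C_c^\infty$. Smooth solutions obey the energy identity
\begin{equation}\label{energy}
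\frac d{dt}\int_{\R^5}\big(u^2+2|\nabla\psi|^2\big)+2\nu\int_{\R^5}\big(|\Lambda^\gamma u|^2+2|\Lambda^\gamma\nabla\psi|^2\big)=0 .
\end{equation}

\section{Self-similar profiles in the plane}

In this section we prove Theorem \ref{profile}. Let $\delta>0$ be sufficiently small, let $a>0$ be sufficiently small depending on $\delta$, and put $L=\log(1/a)$. In Sections 4.1 and 4.2 all implied constants are absolute. We take $\alpha=1-\varepsilon$ and
\[
p(s,z)=z^3+\kappa z^2s+\frac{\sqrt\delta}{a}\,s^2(z\cos\vartheta+s\sin\vartheta),
\]
where the parameters lie in the box
\begin{equation}\label{box}
|\varepsilon|\le\delta^2,\qquad|\kappa|\le L,\qquad0\le\vartheta\le\pi/2 .
\end{equation}
In view of Proposition \ref{key}, we want to solve \eqref{origin} together with
\begin{equation}\label{mueq}
\mu=A|w|p_\theta^2\,e^{G[\mu]}.
\end{equation}

\subsection{Linear estimates}

The two bubbles at $x=(0,\pm1)$ become a single bubble at $w=1$. Write $w=1+a\xi$ with $\xi=\xi_1+i\xi_2$, and define the core
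\[
\Omega=\{|w-1|\le a^{2/3}\}=\{|\xi|\le a^{-1/3}\}.
\]
Let
\[
B(\xi)=\frac8{(1+|\xi|^2)^2},\qquad N\beta(\xi)=-\frac1{2\pi}\int\log|\xi-\xi'|\,\beta(\xi')\,d\xi'.
\]
Then $\int B=8\pi$ and $NB=\log(B/8)$. Outside the core we measure $\mu$ against the weight
\[
\omega(w)=\big(a^2+\delta\sin^4\theta\big)\frac{|w|\br w^{1/4}}{|w-1|^4}\,1_{\Omega^c}.
\]
All functions below are Borel and defined everywhere.

\begin{lemma}\label{outer}
If $|n|\le1$, then $|G[n\omega]|\le C\delta\log(2+|w|)$ everywhere, and on $\Omega$
\[
|G[n\omega](w)-G[n\omega](1)|\le C|w-1|.
\]
\end{lemma}

\begin{proof}
Since $|w-1|\ge(1+|w|)|\sin\theta|$, we have
\[
\omega\le C\delta|w|\br w^{-15/4}+Ca^2|w-1|^{-4}1_{\{a^{2/3}<|w-1|<1/2\}}.
\]
The second term has mass $O(a^{2/3})$ and size $O(a^{-2/3})$. With \eqref{H}, this gives $|K(n\omega)|\le C\delta\log(2+|w|)$. Also
\[
|J(n\omega)|\le C\varphi^2\big(\delta+a^2(|\varphi|+a^{2/3})^{-3}\big)\le C\min(\delta,\varphi^2).
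\]
Now apply \eqref{lip} to the segment $[1,w]$. The first integral is bounded, because
\[
a^2\int_{\Omega^c}|w'-1|^{-4}|w''-w'|^{-1}dw'\le C
\]
uniformly in $w''$. On the triangle we have $|\sin\varphi'|\le C|w-1|$.
\end{proof}

\begin{lemma}\label{core}
Let $|\beta|\le B1_\Omega$, $M=\int\beta\,d\xi$ and $\mu_\beta=a^{-2}\beta(\xi)$. Then
\begin{align}
G[\mu_\beta]&=\frac{ML}{2\pi}+N\beta(\xi)+O\big(\delta^2\log(2+|w|)\big)&&\text{for all }w,\label{core1}\\
G[\mu_\beta]&=\mathrm{const}+N\beta(\xi)+\frac M{4\pi}\,\varepsilon aL\,\xi_1+O(a\br\xi^2)&&\text{on }\Omega.\label{core2}
\end{align}
\end{lemma}

\begin{proof}
With $t=w/w'$ we have
\[
\re(e^{-i\varphi'}H)=-\log|w-w'|+\varepsilon\re H_1+\big[\log|w'|+(\cos\varphi'-1)\re H+\sin\varphi'\im H\big].
\]
The first term contributes $ML/2\pi+N\beta$ to $K\mu_\beta$. The bracket is $O(a|\xi'|+a^2|\xi'|^2|\re H|)$. Since $\int B|\xi'|<\infty$ and $\int_\Omega B|\xi'|^2\le CL$, it contributes $O(a\log(2+|w|))$. Moreover,
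\[
|J\mu_\beta|\le C\varphi^2a^2(a+|\varphi|)^{-3}\le Ca .
\]
Now \eqref{core1} follows from \eqref{H}. For $w,w'\in\Omega$ we have $t-1=a(\xi-\xi')(1+O(a^{2/3}))$, so \eqref{H1} gives
\[
\re H_1(t)=H_1(1)+\tfrac12aL(\xi_1-\xi_1')+O\Big(a|\xi-\xi'|\big(1+\big|\log|\xi-\xi'|\big|\big)\Big).
\]
Integration against $\varepsilon\beta/2\pi$ gives \eqref{core2}.
\end{proof}

Let $Y$ be the Banach space with norm $\|f\|_Y=\sup|f|/\br\xi$, and put
\[
Z_0=\frac{1-|\xi|^2}{1+|\xi|^2},\qquad Z_j=\frac{2\xi_j}{1+|\xi|^2}\quad(j=1,2).
\]

\begin{lemma}\label{liou}
There is a bounded linear map $E\mapsto f$ on $Y$ such that
\[
f=N(Bf)+E+b_1Z_1+b_2Z_2+\mathrm{const},\qquad b_j=-\frac{\int BZ_jE}{\int BZ_j^2}.
\]
\end{lemma}

\begin{proof}
Both $Z_0$ and $\log B$ decrease in $|\xi|$, and $\int BZ_0=0$. Hence $\int BZ_0\log B>0$. We can therefore choose $c$ so that
\[
E_1=E+b_1Z_1+b_2Z_2+c(\log B-1)
\]
is orthogonal to $Z_0,Z_1,Z_2$ in the measure $B\,d\xi$. Under stereographic projection, $\Delta f_1+Bf_1=-BE_1$ becomes $(\Delta_{S^2}+2)f_1=-2E_1$. The kernel of this operator is spanned by $Z_0,Z_1,Z_2$, and $\|E_1\|_{L^{3/2}(S^2)}\le C\|E\|_Y$. So there is a solution $f_1\in W^{2,3/2}(S^2)\subset C(S^2)$ that depends linearly and boundedly on $E$.

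Set $f=E_1+c+f_1$. Since $\Delta\log B=-B$, the function $f-E-b_1Z_1-b_2Z_2-N(Bf)$ is harmonic. It grows at most logarithmically, so it is constant.
\end{proof}

\subsection{The nonlinear problem}

Let $X$ be the set of pairs $(f,n)$ with $\|f\|_Y\le a^{3/5}$ and $\|n\|_\infty\le100$. We give it the metric of the norm $a^{-3/5}\|f\|_Y+\|n\|_\infty$. For $(f,n)\in X$ define
\begin{gather*}
\beta=Be^f1_\Omega,\qquad\mu=\mu_\beta+n\omega,\qquad A=\mu(1)\,e^{-G[\mu](1)},\\
F(\xi)=\log(|w|p_\theta^2)+G[\mu]-N(B+Bf)\ \text{ on }\Omega,\qquad E=\big(F(\xi)-F(0)\big)1_\Omega .
\end{gather*}
Let $\tilde f,b_1,b_2$ be given by Lemma \ref{liou}, and let
\[
\tilde n=A|w|p_\theta^2e^{G[\mu]}/\omega\ \text{ on }\Omega^c,\qquad\tilde n=0\ \text{ on }\Omega .
\]

Suppose that $(\tilde f,\tilde n)=(f,n)$ and $b_1=b_2=0$. Then \eqref{mueq} holds off $\Omega$. On $\Omega$, the identity $NB=\log(B/8)$ shows that $\mu$ is a constant multiple of $|w|p_\theta^2e^{G[\mu]}$. Evaluation at $w=1$ shows that the constant is $A$. Thus \eqref{mueq} holds everywhere.

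\medskip\noindent\emph{Step 1. The map $(f,n)\mapsto(\tilde f,\tilde n)$ preserves $X$.}
On $\Omega$ we have $|f|\le Ca^{4/15}$, and $M=\int\beta=8\pi+O(a^{3/5})$. Write
\[
F=\log(|w|p_\theta^2)+\big(G[\mu_\beta]-N\beta\big)+G[n\omega]+N(\beta-B-Bf).
\]
On $\Omega$ we have $\theta=\frac12a\xi_2+O(a^2|\xi|^2)$ and $p_\theta=1+\kappa\theta+O(\theta^2/a)$. So the first term is $\kappa a\xi_2+O(a\br\xi^2)$. The density $\beta-B-Bf$ is $O(a^{6/5}\br\xi^{-2})$ on $\Omega$ and $O(|\xi|^{-4}+a^{3/5}|\xi|^{-3})$ off $\Omega$. So the last term has gradient $O(a)$. Lemmas \ref{outer} and \ref{core} handle the other two terms, and we obtain
\begin{equation}\label{E}
E=2\varepsilon aL\,\xi_1+\kappa a\,\xi_2+O(a\br\xi^2)\qquad\text{on }\Omega .
\end{equation}
Hence $\|\tilde f\|_Y\le C\|E\|_Y\le Ca^{2/3}\le a^{3/5}$.

Next, $N\beta(0)=o(1)$ as $a\to0$, and $N\beta=-\frac M{2\pi}\log|\xi|+O(|\xi|^{-1})$ off $\Omega$. By \eqref{core1} and Lemma \ref{outer},
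\begin{equation}\label{Gout}
A=8a^2e^{O(\delta)},\qquad G[\mu]=-4\log|w-1|+O\big(\delta\log(2+|w|)\big)\quad\text{on }\Omega^c .
\end{equation}
Since $a^2\kappa^4\le\delta$, we have $a^2p_\theta^2\le6(a^2+\delta\sin^4\theta)$. Therefore $|\tilde n|\le100\br w^{-1/8}$.

\medskip\noindent\emph{Step 2. The map is a contraction.}
Let a dot denote the derivative along a segment in $X$. Then $|\dot\beta|\le Ca^{-1/3}\|\dot f\|_YB$. We apply Lemma \ref{core} to $\dot\beta$ and Lemma \ref{outer} to $\dot n$. The derivative of $\beta-B-Bf$ is $B(e^f-1)\dot f$ on $\Omega$ and $-B\dot f$ off $\Omega$, so its potential has gradient $O(a^{3/5}\|\dot f\|_Y)$. Thus
\[
\|\dot E\|_Y\le Ca^{1/3}\|\dot f\|_Y+Ca\|\dot n\|_\infty .
\]
In the same way,
\[
|\dot A/A|+|G[\dot\mu]|\le C\big(a^{-1/3}L\|\dot f\|_Y+\delta\|\dot n\|_\infty\big)\log(2+|w|).
\]
The logarithm is absorbed by the factor $\br w^{-1/8}$ in the bound for $\tilde n$. In the metric of $X$, the Lipschitz constant is therefore at most $C(\delta+a^{4/15}L)\le1/2$. The map depends continuously on the parameters in \eqref{box}, and hence so does its fixed point.

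\medskip\noindent\emph{Step 3. Choice of the parameters.}
By \eqref{PW0}, it remains to make $b_1$, $b_2$ and
\[
b_0=\frac1\pi\int\cos\varphi\;\mu\,dw-\alpha(2\alpha+6)
\]
vanish at the fixed point. Since $\int B|Z_j|\br\xi^2<\infty$ for $j=1,2$, formula \eqref{E} gives
\begin{equation}\label{b12}
b_1=-2c_a\varepsilon aL+O(a),\qquad b_2=-c_a\kappa a+O(a),
\end{equation}
where $c_a=\int_\Omega BZ_1\xi_1/\int BZ_1^2$ is bounded below by a positive constant.

The core contributes $8+O(a^{3/5})$ to the first term of $b_0$, while $\alpha(2\alpha+6)=8+O(\delta^2)$. Off the core we use \eqref{Gout}, the bound $\int\omega\le C\delta$, and
\[
a^2p_\theta^2=\delta\sin^4\theta\cos^2(\theta-\vartheta)+O(aL\sin^2\theta+a^2L^2).
\]
The last error contributes $O(aL^2+a^{2/3}L^2)$. We obtain
\begin{equation}\label{b0}
b_0=\frac{8\delta}\pi I(\vartheta)+O(\delta^2),\qquad I(\vartheta)=\int_{-\pi}^\pi\cos\varphi\,\sin^4\theta\,\cos^2(\theta-\vartheta)\,j(|\varphi|)\,d\varphi,
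\end{equation}
where $\theta=\varphi/2$ and, for $0<\varphi<\pi$,
\[
j(\varphi)=\int_0^\infty\frac{\rho^2\,d\rho}{\big((\rho-1)^2+4\rho\sin^2\theta\big)^2}=\frac{\pi-\varphi+\sin\varphi\cos\varphi}{2\sin^3\varphi}.
\]
The integral form shows that $j(\varphi)\sin^6\theta$ is strictly increasing on $(0,\pi)$. Hence $I(\pi/2)<0$. The closed form, together with $\int_0^\pi(\pi-\varphi)\tan\frac\varphi2\,d\varphi=2\pi\log2$, gives
\[
I(0)=\frac18\int_0^\pi\Big[(\pi-\varphi)\Big(\sin\varphi-\tan\frac\varphi2\Big)+\cos^2\varphi\,(1-\cos\varphi)\Big]d\varphi=\frac\pi{16}(3-4\log2)>0 .
\]

By \eqref{b12} and \eqref{b0}, $b_1$ has opposite signs on the faces $\varepsilon=\pm\delta^2$ of the box. The same holds for $b_2$ on the faces $\kappa=\pm L$, and for $b_0$ on the faces $\vartheta=0,\pi/2$. The Poincar\'e--Miranda theorem gives a common zero. We have thus solved \eqref{mueq} and \eqref{origin} with $|\alpha-1|\le\delta^2$.

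\subsection{Smoothness and decay}

From now on the parameters are fixed, and constants may depend on them. Let $G=G[\mu]$. It is locally bounded, and \eqref{Gout} gives
\begin{equation}\label{eG}
e^G\le C\br x^{-15/2},\qquad W=4Ap^2e^G\le\overline W(|x|):=C|x|^6\br x^{-15/2}.
\end{equation}
In particular, Proposition \ref{key} applies.

\medskip\noindent\emph{Step 1. $G$ is Lipschitz.}
For $|x-x'|\le|x|/2$ let $y(\sigma)=|G(\sigma x)-G(\sigma x')|$. We use the Lipschitz bound for $K\mu$, formula \eqref{J}, and $\int_0^{|x|}\overline W\,d\rho/\rho\le C\min(1,|x|)$. They give
\[
y(\sigma)\le C|x-x'|+C\int_0^\sigma\overline W(\sigma'|x|)\,y(\sigma')\,\frac{d\sigma'}{\sigma'}\qquad(0<\sigma\le1).
\]
Gronwall's inequality gives $y(1)\le C|x-x'|$. Hence $W$ is Lipschitz, and $W,PW\in W^{1,q}$ for $2<q<\infty$.

Equation \eqref{Geq} has only one continuous solution with $G(0)=0$, so
\[
G(x)=\int_0^1k(\sigma)\big(PW(0)-PW(\sigma x)\big)\,d\sigma .
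\]
Consequently, whenever $j\ge1$ and $\nabla^jW\in L^q$,
\begin{equation}\label{DG}
\nabla^jG=-PS,\qquad S=\int_0^1k(\sigma)\sigma^j(\nabla^jW)(\sigma\,\cdot)\,d\sigma\in L^q .
\end{equation}
In particular, $\nabla G\in L^q$.

\medskip\noindent\emph{Step 2. Higher derivatives.}
Suppose that $\nabla G\in W^{j-1,q}$ for all $q\in(2,\infty)$. By \eqref{eG}, $\nabla^jW-W\nabla^jG\in W^{1,q}$. Writing $d_hF=F(\cdot+h)-F$, we get
\begin{equation}\label{dh}
\|d_h\nabla^jW-W\,d_h\nabla^jG\|_{L^q}\le C|h| .
\end{equation}
Let $\Phi>0$ be smooth, and constant outside a compact set. The Calder\'on commutator $[\Phi,P]\nabla$ is bounded on $L^q$. Hence
\[
\|\Phi\,d_hPS\|_{L^q}\le C_q\|\Phi\,d_hS\|_{L^q}+C_\Phi|h|,
\]
where $C_q$ is the norm of $P$. Put $y(\eta)=\sup_{|h|\le\eta}\|\Phi\,d_h\nabla^jG\|_{L^q}$, which is finite. By \eqref{DG} and \eqref{dh},
\[
y(\eta)\le C_\Phi\,\eta+C_q\,y(\eta)\int_0^1k(\sigma)\sigma^{j-2/q}\sup_x\frac{W(x)\Phi(x/\sigma)}{\Phi(x)}\,d\sigma .
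\]

Given $\epsilon>0$, the set $\{W\ge\epsilon\}$ is a compact subset of $\R^2\setminus\{0\}$. Take $\Phi=\Phi_0^l$, where $\Phi_0$ is radial, nonincreasing, and strictly decreasing near that set. For each $\sigma<1$ the supremum is at most $\|W\|_\infty$, and it is at most $\epsilon$ for large $l$. By dominated convergence we can choose $\epsilon$ and $l$ so that the coefficient of $y(\eta)$ is at most $1/2$. Then $y(\eta)\le C\eta$, and so $\nabla^{j+1}G\in L^q$.

\medskip\noindent\emph{Step 3. Conclusion.}
By induction, $G$ is smooth and all its derivatives of positive order are bounded. So \eqref{ansatz} defines a smooth solution of \eqref{prof}, and \eqref{eG} gives $|\nabla^jU|\le C_j\br x^{-3/4}$. By \eqref{P}, $|\nabla^jPU^2|\le C_j\br x^{-1}$. Since $V(x)=-\int_0^1\sigma^{\alpha-1}(PU^2)(\sigma x)\,d\sigma$ and $\alpha>3/4$, the function $V$ obeys \eqref{decay} as well. As $\delta$ is arbitrarily small, Theorem \ref{profile} follows. \hfill$\Box$

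\section{Blowup of the 3D model}

We now prove Theorem \ref{main}. Fix a profile $\Theta=(U,V)$ with $\alpha>\max(2\gamma,9/10)$. Choose $\lambda_0$ and $q<\infty$ with
\begin{equation}\label{exps}
0<4\lambda_0<\min(\alpha-2\gamma,\,2/5),\qquad 6/q<\lambda_0/2 .
\end{equation}
We write $\|\cdot\|_m$ for the $W^{m,q}$ norm, on $\R^2$ or on $\R^5$.

Put $\alpha(T-t)=e^{-\alpha\tau}$, $R=e^\tau$ and $(u,v)(x,t)=R^\alpha\mathbf w(Rx,\tau)$. The time $t=0$ corresponds to $\tau=\tau_0$, which will be large. Equation \eqref{model} becomes
\begin{equation}\label{resc}
\partial_\tau\mathbf w+\mathcal A_5\mathbf w=Q_5(\mathbf w,\mathbf w),\qquad\mathcal A_5=D+\alpha+\nu R^{2\gamma-\alpha}\Lambda^{2\gamma}.
\end{equation}
We also set $\mathcal A_2=D+\alpha$ on $\R^2$. Constants below do not depend on $\tau$ or $\tau_0$.

\subsection{From the plane to a circle}

Let $0\le\chi\le1$ be smooth on $\R^2$, equal to $1$ on $|x|\le1/4$ and supported in $|x|\le1/2$. Write $\chi_\rho=\chi(\cdot/\rho)$. We lift planar functions to $\R^5$ by
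\[
\cE f=(\chi_Rf)(r-R,z).
\]
Then $(\partial_\tau+D)\cE f=\cE(\partial_\tau+D)f$ and $\|\cE f\|_m\le CR^{3/q}\|f\|_m$.

\begin{lemma}\label{lift}
For each $m\ge1$ and $R\ge1$,
\[
\|Q_5(\cE\Theta,\cE f)-\cE Q_2(\Theta,f)\|_m\le CR^{-2/5+3/q}\|f\|_m .
\]
\end{lemma}

\begin{proof}
By \eqref{decay}, replacing $\chi_R^2$ by $\chi_R$ costs $CR^{-3/4+3/q}\|f\|_m$. It remains to estimate $P\cE W-\cE PW$ for $W=Uf_1$. Let $1/q_1=1/5+1/q$. Since $U\in W^{m,5}(\R^2)$, we have $\|W\|_{W^{m,q_1}}\le C\|f\|_m$.

Define $\Psi$ on $\R^2$ by $\nabla\Psi=\nabla\partial_z\Delta^{-1}W$, with zero mean on $|x|\le R$. Then $\Psi_z=PW$ and $\Delta\Psi=W_z$. On $\R^5$ we have $\Delta\cE\Psi=\partial_z\cE W+e$, where
\[
e=\tfrac3r\partial_r(\chi_R\Psi)+2\nabla\chi_R\cdot\nabla\Psi+\Psi\Delta\chi_R-W\partial_z\chi_R
\]
and the derivatives on the right are planar. Applying $\partial_z\Delta^{-1}$, we find
\[
P\cE W-\cE PW=\Psi\,\partial_z\chi_R-\partial_z\Delta^{-1}e .
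\]
By Poincar\'e's inequality, both $e$ and $\nabla(\Psi\partial_z\chi_R)$ have $W^{m,q_1}(\R^5)$ norm at most $CR^{-1+3/q_1}\|f\|_m$. The Sobolev and Hardy--Littlewood--Sobolev inequalities in $\R^5$ finish the proof, because $-1+3/q_1=-2/5+3/q$.
\end{proof}

\subsection{The linearized equations}

Let $\varrho_h$ be a nonnegative radial mollifier of width $h$, in dimension $2$ or $5$, and let $R\ge2\rho$. Define
\[
\cM_2g=\chi_\rho\,(\varrho_h*g),\qquad\cM_5g=\chi_\rho(r-R,z)\,(\varrho_h*g),
\]
and
\[
\mathcal B_2g=2Q_2(\Theta,g-\cM_2g),\qquad\mathcal B_5g=2Q_5(\cE\Theta,g-\cM_5g).
\]

\begin{lemma}\label{stable}
One can choose $\rho$, $m$ and $h$ so that the propagator of $\partial_\tau g+\mathcal A_dg=\mathcal B_dg$ from $\tau'$ to $\tau$ has norm at most $Ce^{-(\tau-\tau')/2}$. This holds on $W^{m,q}(\R^5)$ for $d=5$, and on $W^{m+1,q}(\R^2)$ for $d=2$.
\end{lemma}

\begin{proof}
Let $[g]_j$ be the sum of the $L^q$ norms of the derivatives of order $j$. The propagator of $\partial_\tau g+\mathcal A_dg=0$ is a multiple of a dilation, composed with a fractional heat flow. It multiplies $[g]_j$ by at most $e^{-(\alpha+j-5/q)(\tau-\tau')}$, and $\alpha-5/q>0.85$.

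Write $g-\cM_dg=(1-\chi_\rho)g+\chi_\rho(g-\varrho_h*g)$. By \eqref{decay} we can fix $\rho$ so that the first part contributes at most $\frac18[g]_0$ to $[\mathcal B_dg]_0$. The Leibniz rule and interpolation then give
\[
[\mathcal B_dg]_0\le\big(\tfrac18+C_1h\big)[g]_0+C_1h[g]_m,\qquad[\mathcal B_dg]_m\le C_0[g]_m+C_1[g]_0 .
\]
Here $C_0$ depends only on $q$ and $\|\Theta\|_\infty$. The constant $C_1$ depends on $m$ but not on $h$.

Take $m\ge C_0+1$. By Duhamel's formula, $([g]_0,[g]_m)$ is dominated by the solution, with the same initial values, of
\[
y_0'=-\big(0.85-\tfrac18-C_1h\big)y_0+C_1h\,y_m,\qquad y_m'=-y_m+C_1y_0 .
\]
For small $h$, the quantity $y_0+y_m/(8C_1)$ decays at least at the rate $1/2$. The same argument works with $m+1$ in place of $m$.
\end{proof}

The operator $\mathcal L=-\mathcal A_2+2Q_2(\Theta,\cdot)$ on $W^{m+1,q}(\R^2)$ differs from $-\mathcal A_2+\mathcal B_2$ by the compact operator $2Q_2(\Theta,\cM_2\,\cdot)$. Compact perturbations of the generator do not change the essential growth bound of a semigroup \cite[Ch.~IV.2, V.3]{EN}. Hence the spectrum of $\mathcal L$ with real part greater than $-1/4$ consists of finitely many eigenvalues of finite multiplicity.

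Fix $\lambda\in(\lambda_0,2\lambda_0)$ such that no eigenvalue has real part $-\lambda$. Let $\Pi$ be the spectral projection onto the eigenvalues with real part greater than $-\lambda$. On the range of $I-\Pi$ the growth bound is less than $-\lambda$. Therefore
\begin{equation}\label{green}
f(\tau)=\int_{\tau_0}^\tau e^{(\tau-\tau')\mathcal L}(I-\Pi)F\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\mathcal L}\Pi F\,d\tau'
\end{equation}
solves $\partial_\tau f=\mathcal Lf+F$ and satisfies $\sup e^{\lambda\tau}\|f\|_{m+1}\le C\sup e^{\lambda\tau}\|F\|_{m+1}$.

\subsection{Proof of Theorem \ref{main}}

We look for $\mathbf w=\cE(\Theta+f)+g$, with $f$ planar and $g$ axisymmetric. Let $\cM'g$ be $\cM_5g$ regarded as a function of $(r-R,z)\in\R^2$. Then $\cE\cM'g=\cM_5g$ and $\|\cM'g\|_{m+1}\le C\|g\|_0$. By \eqref{prof}, equation \eqref{resc} follows from the system
\begin{align}
\partial_\tau f&=\mathcal Lf+2Q_2(\Theta,\cM'g),\label{inner}\\
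\partial_\tau g+\mathcal A_5g&=\mathcal B_5g+\mathcal R,\label{out}
\end{align}
where, with $f_*=\Theta+2f+2\cM'g$,
\[
\mathcal R=Q_5(\cE f+g,\cE f+g)-\nu R^{2\gamma-\alpha}\Lambda^{2\gamma}\cE(\Theta+f)+\big[Q_5(\cE\Theta,\cE f_*)-\cE Q_2(\Theta,f_*)\big].
\]

We choose the datum of $g$ so that $\mathbf w(\tau_0)$ is admissible. Let $\mathcal S$ first mollify at scale $h'$, and then replace the second component $v$ by
\[
v-l^{-1}\phi(z/l)\int v\,dz,\qquad\text{where }\phi\in C_c^\infty(\R),\ \int\phi=1 .
\]
At $\tau=\tau_0$, the operator $(\mathcal S-I)\cE$ maps $W^{m+1,q}(\R^2)$ to $W^{m,q}(\R^5)$ with norm at most $CR^{3/q}\big(h'+(R/l)^{1-1/q}\big)$. Given $\tau_0$, we choose $h'$ and $l$ so that this is at most $e^{-\tau_0}$. We impose
\begin{equation}\label{datum}
g(\tau_0)=(\mathcal S-I)\,\cE\big(\Theta+f(\tau_0)\big).
\end{equation}

Consider the set of continuous axisymmetric $g:[\tau_0,\infty)\to W^{m,q}(\R^5)$ with $\sup e^{\lambda\tau}\|g\|_m\le1$. Given such a $g$, solve \eqref{inner} by \eqref{green}. The solution $f$ is linear in $g$, and $\|f\|_{m+1}\le Ce^{-\lambda\tau}$. The space $W^{m,q}(\R^5)$ is an algebra, and $\Lambda^{2\gamma}$ maps $W^{m+1,q}$ to $W^{m,q}$. Lemma \ref{lift} and \eqref{exps} therefore give
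\[
\|\mathcal R\|_m\le C\big(R^{-2\lambda+6/q}+R^{2\gamma-\alpha+3/q}+R^{-2/5+3/q}\big)\le Ce^{-(\lambda+\lambda_0/2)\tau}.
\]
Let $\tilde g$ solve \eqref{out} with this forcing $\mathcal R$ and the datum \eqref{datum}. By Lemma \ref{stable},
\[
\sup e^{\lambda\tau}\|\tilde g\|_m\le Ce^{-\lambda_0\tau_0/2}.
\]
Since $\mathcal R$ is a polynomial of degree two in $g$ and \eqref{datum} is affine, the same estimates bound the Lipschitz constant of $g\mapsto\tilde g$ by $Ce^{-\lambda_0\tau_0/2}$. For large $\tau_0$ there is a fixed point.

The resulting $(u,v)$ solves \eqref{model} in $C([0,T);W^{m,q})$. Its datum is a rescaling of $\mathcal S\cE(\Theta+f(\tau_0))$, so it is axisymmetric and belongs to $C_c^\infty$. Moreover $\int v_0\,dz=0$, so $\psi_0=\int_{-\infty}^zv_0\,dz'$ belongs to $C_c^\infty$ too. By Section 3, the solution is smooth and has finite energy on $[0,T)$. Finally,
\[
\|\mathbf w-\Theta(r-R,z)\|_{L^\infty}\le CR^{-3/4}+\|f\|_{L^\infty}+\|g\|_{L^\infty}\le CR^{-\lambda}.
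\]
Since $\ell=1/R$, this is \eqref{asym}. \hfill$\Box$

\begin{remark}
In \eqref{inner} the function $g$ enters only through a smoothing operator. Thus $f$ is one derivative smoother than $g$, and this pays for the dissipative term in $\mathcal R$. The integral from $+\infty$ in \eqref{green} selects the data in the finitely many directions that do not decay fast enough.
\end{remark}

\section{Regularity away from the axis for $\gamma\ge1/2$}

We prove Theorem \ref{sharp}. Let $\eta(r)$ be a smooth cutoff that vanishes near $r=0$ and equals $1$ for $r\ge r_0$. The map $g\mapsto\eta\,r^{3/2}g$ is bounded from axisymmetric $H^s(\R^5)$ to $H^s(\R^2)$ for $s=0$ and $s=1$, and hence for $s=1/2$. Since $H^{1/2}(\R^2)\subset L^4(\R^2)$, axisymmetric functions satisfy
\begin{equation}\label{sob}
\|g\|_{L^4(\{r>r_0\})}\le C\|g\|_{H^\gamma(\R^5)}.
\end{equation}

Let $f=(u,v)$, $q=11$ and $g=(|u|^{q/2},|v|^{q/2})$. Multiply the two equations of \eqref{model} by $|u|^{q-2}u$ and $|v|^{q-2}v$. For the dissipation we use the Stroock--Varopoulos inequality
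\[
\int|u|^{q-2}u\,\Lambda^{2\gamma}u\ge c\,\big\|\Lambda^\gamma|u|^{q/2}\big\|_{L^2}^2 .
\]
For the nonlinearity we use the boundedness of $P$ on $L^{(q+1)/2}$, and then \eqref{sob}. We obtain
\[
\frac d{dt}\|g\|_{L^2}^2+c\nu\|\Lambda^\gamma g\|_{L^2}^2\le C\int|f||g|^2\le C\|f\|_{L^\infty(\{r\le r_0\})}\|g\|_{L^2}^2+C\|f\|_{H^\gamma}\|g\|_{H^\gamma}\|g\|_{L^2}.
\]
By \eqref{energy}, $\|f\|_{H^\gamma}^2$ is integrable on $[0,T)$. Young's inequality, \eqref{axis} and Gronwall's inequality show that $f$ stays bounded in $L^q$. Hence $Q_5(f,f)$ stays bounded in $L^{q/2}$.

The semigroup $e^{-\nu t\Lambda^{2\gamma}}$ maps $L^{q/2}(\R^5)$ to $L^\infty$ with norm $Ct^{-5/(\gamma q)}$, and $5/(\gamma q)\le10/11$. By Duhamel's formula, $f$ is bounded on $[0,T)$. By Section 3, the solution extends beyond $T$. \hfill$\Box$

\end{document}
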